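# Unital quantum channels violate the noncommutative Matsaev inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Junge and Le Merdy showed that, for $p\neq2$, some completely positive contraction on a Schatten space $S^p_k$ has no isometric dilation. We show that even the von Neumann type inequality which a dilation would imply can fail. It fails for every $p\ne2$ in $(1,\infty)$, for explicit unital trace-preserving completely positive maps on matrix algebras. This answers a question of Peller negatively. We also characterise dilatability of unital trace-preserving positive maps on matrices, and reduce the Junge–Le Merdy example to the optimal size $k=2$. As a by-product, the classical Matsaev conjecture is false for every $p\neq2$.

## 1. Introduction

Throughout, $1<p<\infty$, $p\ne2$ and $p'=p/(p-1)$. We write $L^p(N)$ for the Haagerup space of an arbitrary von Neumann algebra $N$.

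An operator $u$ on $L^p(M)$ is *dilatable* if $u^n=QU^nJ$ for all $n\ge0$, where $U$ is an invertible isometry of some $L^p(N)$ and $J,Q$ are contractions. It has a *rigid factorisation* if $u=T'^*T$ for linear isometries $T:L^p(M)\to L^p(N)$ and $T':L^{p'}(M)\to L^{p'}(N)$. A dilatable operator has a rigid factorisation, with $T=UJ$ and $T'=Q^*$.

Let $S$ be the bilateral shift. For a polynomial $\varphi$, put
$$\|\varphi\|_{p,\rm nc}=\sup_N\|\varphi(S)\|_{\ell^p(\mathbb Z;L^p(N))\to\ell^p(\mathbb Z;L^p(N))}.$$
By transference, every dilatable operator satisfies the *noncommutative Matsaev inequality*
$$\|\varphi(u)\|\le\|\varphi\|_{p,\rm nc}\qquad\text{for all polynomials }\varphi. \tag{M}$$

### Previously known results

- Positive contractions on commutative $L^p$-spaces are dilatable [AS].
- Junge and Le Merdy [JL] found, for large $k$, a completely positive contraction on $S^p_k$ with no rigid factorisation.
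- Haagerup and Musat [HM] found unital channels that are not factorizable through $*$-homomorphisms. Duquet [Du] proved that a unital positive Schur multiplier has a *completely* isometric dilation on $S^p_k$ exactly when it is factorizable. This gives a map on $S^p_4$ with no such dilation.
- Matsaev conjectured that $\|\varphi(u)\|\le\|\varphi(S)\|_{\ell^p\to\ell^p}$ for all contractions $u$ on commutative $L^p$. Drury [Dr] disproved this for $p=4$ by computer.
- Peller asked whether every contraction on $S^p$ satisfies the analogous inequality. Its right side is the norm of $\varphi(S)$ on $\ell^p(S^p)$, which is at most $\|\varphi\|_{p,\rm nc}$. See Arhancet [Ar], who proved the inequality for large classes of Schur and Fourier multipliers.

To my knowledge, Peller's question was open, as was Matsaev's conjecture for general $p$. The absence of a dilation does not by itself settle such questions. Indeed the other main consequence of Akcoglu's theorem, the maximal ergodic inequality, was recently shown to hold for all positive contractions on noncommutative $L^p$ [ME].

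### New results

For a contraction $w$ on a Banach space $E$, define its *delay* $w_L$ on $\ell^p_L(E)$ by
$$w_L(\xi_0,\dots,\xi_{L-1})=(w\xi_{L-1},\xi_0,\dots,\xi_{L-2}).$$
Thus $w_1=w$ and $(w_L)^L=w\oplus\dots\oplus w$.

**Theorem A.** *Let $w(x)=\frac12(\operatorname{Tr}(x)1-x^{\mathsf T})$ be the Werner–Holevo channel on $M_3$. Define a unital trace-preserving completely positive map on $M_{3L}=M_L(M_3)$ by*
$$u_L([x_{ij}])=\operatorname{diag}\big(w(x_{L-1,L-1}),x_{00},\dots,x_{L-2,L-2}\big).$$
*No $u_L$ has a rigid factorisation on $S^p_{3L}$. For all $L\geq L_0(p)$ there is a polynomial $\varphi$ with*
$$\|\varphi(u_L)\|_{S^p_{3L}\to S^p_{3L}}>\|\varphi\|_{p,\rm nc}.$$

The first assertion contains the main theorem of [JL]. The second also excludes dilations to isometries of any subspace of a quotient of any $L^p(N)$; see Section 2. The direct sum of the $u_L$, composed with the block-diagonal expectation, is a single channel on $B(\ell^2)$ that answers Peller's question negatively for all $p\neq 2$.

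Theorem A follows from a characterisation. Let $\tau$ be the normalised trace on $M_k$. Call $w:M_k\to M_k$ *Jordan factorizable* if
$$\tau(x\,w(y))=\tau_R(\tilde\pi(x)\pi(y))\qquad(x,y\in M_k)$$
for some von Neumann algebra $R$ with a faithful normal tracial state $\tau_R$, and some unital Jordan $*$-homomorphisms $\pi,\tilde\pi:M_k\to R$.

**Theorem B.** *For a unital trace-preserving positive map $w$ on $M_k$, acting on $S^p_k$, the following are equivalent:*

1. *$w_L$ satisfies* (M) *for infinitely many $L$;*
2. *$w$ has a rigid factorisation;*
3. *$w$ is dilatable;*
4. *every $w_L$ is dilatable;*
5. *$w$ is Jordan factorizable.*

*In particular, these conditions do not depend on $p\ne2$.*

**Theorem C.** *Let $h=\operatorname{diag}(h_1,h_2)$, with $h_1\neq h_2$ positive and $\tau(h^p)=1$. Let $\sigma=E_{12}+E_{21}$ and $P_\pm=(1\pm\sigma)/2$. Then*
$$u(x)=h^{1/2}(P_+xP_++P_-xP_-)h^{1/2}$$
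*is a completely positive contraction on $S^p_2$ with no rigid factorisation.*

**Theorem D.** *Let $r=\min(p,p')$, and put*
$$D=2^{-1/r}\begin{pmatrix}1&i\\ i&1\end{pmatrix},\qquad \varphi_L(z)=z^{L+2}+2^{-1/r}\big(\tfrac i2z+z^2+\tfrac i2z^3\big).$$
*The delay $D_L$ is a contraction on the commutative space $\ell^p_{2L}$. There is $\varepsilon_p>0$ such that, for all $L>3$,*
$$\|\varphi_L\|_{p,\rm nc}\le2-\varepsilon_p,\qquad \|\varphi_L(D_L)\|\ge2(1-3/L)^{1/p}.$$
*Hence Matsaev's conjecture fails for every $p\ne2$.*

The polynomial in Theorem A comes from a separation argument and is not explicit. We do not decide whether (M) holds up to a constant for completely positive contractions.

The main work is the implication (1)⇒(5). Inequality (M) yields only translation-averaged correlations of a single vector (Section 3). The equality case of a two-point inequality turns these into correlations of projections (Section 4). A combinatorial argument then recovers Jordan homomorphisms (Section 5).

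## 2. Preliminaries

We use the following standard facts [PX, Hi]. The dual of $L^p(N)$ is $L^{p'}(N)$ under the trace pairing. These spaces satisfy Clarkson's inequalities, so they are uniformly convex and uniformly smooth with moduli independent of $N$. The class is closed under $\ell^p$-sums and, by Raynaud's theorem [Ra], under ultrapowers.

A Jordan $*$-homomorphism $\pi$ from $M_k$ into a von Neumann algebra splits as $\pi_++\pi_-$, a $*$-homomorphism plus a $*$-antihomomorphism with orthogonal ranges [St]. A linear map on $M_k$ that sends projections to projections is a Jordan $*$-homomorphism. Indeed it preserves orthogonality of projections, and the spectral theorem applies.

We use transference [CW] in the following form. If $U_1,\dots,U_d$ are commuting invertible isometries of a Banach space $E$, and $c$ is finitely supported on $\mathbb Z^d$, then $\|\sum_nc(n)U^n\|$ is at most the norm of convolution by $c$ on $\ell^p(\mathbb Z^d;E)$. For polynomials in one isometry, invertibility is unnecessary [Ar, Section 2]. The convolution norm does not increase on passing to a subspace or quotient of $E$. This justifies the consequence stated after Theorem A.

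For $a=u|a|\in L^p(N)$, put
$$a^\sharp=|a|^{p-1}u^*,\qquad [a,b]=\operatorname{tr}(a^\sharp b).$$
Then $[a,\cdot]$ is the unique functional of norm $\|a\|^{p-1}$ that takes the value $\|a\|^p$ at $a$. Consequently *linear isometries preserve $[\cdot,\cdot]$*.

Let $q$ be the support of $|a|$, and let $N_a$ be the algebra of elements of $qNq$ commuting with $|a|$. It carries the faithful normal finite trace $\tau_a(m)=\operatorname{tr}(|a|^pm)$. For normal $m\in N_a$ and any $m'\in N_a$,
$$(am)^\sharp=m^\sharp a^\sharp,\qquad [am,am']=\tau_a(m^\sharp m'). \tag{2.1}$$

On $M_k$ we use the normalised trace; this does not affect operator norms. The symbol $\mathbb E$ denotes an average over a finite group.

## 3. From the polynomial inequality to correlations

For a finite abelian group $G$ and functions $X',X:G\to L^p(N)$, put
$$[X',X]_s=\mathbb E_g[X'(g),X(g-s)].$$
Say that a contraction $w$ on $S^p_k$ has *property* (C) if, for every $G$ and every $x:G\to S^p_k$, there are $N$ and $X,\tilde X:G\to L^p(N)$ with
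$$[X,X]_s=[\tilde X,\tilde X]_s=[x,x]_s,\qquad[\tilde X,X]_s=[x,wx]_s\qquad(s\in G). \tag{3.1}$$

**Proposition 1.** *If $w$ has a rigid factorisation, or if $w_L$ satisfies* (M) *for infinitely many $L$, then $w$ has property* (C).

*Proof.* Suppose first that $w=T'^*T$. Put $X=Tx$, and define $\tilde X$ by $\tilde X(g)^\sharp=T'(x(g)^\sharp)$. The vector $T'^*\tilde X(g)$ has norm at most $\|x(g)\|$, and its pairing with $x(g)^\sharp$ is $\|x(g)\|^p$. By strict convexity it equals $x(g)$. Now (3.1) follows.

Suppose next that infinitely many $w_L$ satisfy (M). Write $G=\prod_{i=1}^d\mathbb Z_{m_i}$, give $G$ its uniform probability, and normalise $\mathbb E\|x(g)\|^p=1$. Put $V_sX(g)=X(g-s)$. For $c=(c_0,c_1)\in\mathbb C^G\times\mathbb C^G$, let $\|c\|$ be the supremum over $N$ of the norm of
$$C=\sum_s(c_0(s)+c_1(s)S)V_s\quad\text{on }L^p(\mathbb Z\times G;L^p(N)).$$

*Step 1: lifting to one variable.* We use a discrete form of Jodeit's extension [Jo]. Tile $\mathbb Z^d$ periodically by boxes with sides $m_1,\dots,m_d$. Reduction modulo $(m_i)$ identifies each box with $G$. Let $C$ act separately on each set $\mathbb Z\times\text{box}$, and average over the translates of the tiling. The result has norm at most $\|c\|$. It is convolution on $\mathbb Z\times\mathbb Z^d$ with the kernel
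$$c_\epsilon(n\bmod m)\,\psi(n),\qquad \epsilon\in\{0,1\},\quad\psi(n)=\prod_i(1-|n_i|/m_i)_+.$$
The weights $\psi(n)$ sum to $1$ over each residue class.

Let $B>2\max m_i$ be a common multiple of the $m_i$. Put $\nu(n)=\sum_i(n_i+m_i)B^{i-1}$ and
$$\varphi(z)=\sum_{\epsilon,n}c_\epsilon(n\bmod m)\,\psi(n)\,z^{\epsilon L+\nu(n)}.$$
Transference, applied to $S^L,S,S^B,\dots,S^{B^{d-1}}$, gives $\|\varphi\|_{p,\rm nc}\le\|c\|$.

*Step 2: testing the delay.* For $0\le t<L$, let $t_1,\dots,t_d$ be the lowest $d$ digits of $t$ in base $B$. Set $\gamma(t)=(t_i\bmod m_i)_i\in G$ and $\xi_t=x(\gamma(t))$.

Suppose $t_i\ge2m_i$ for all $i$. If $\psi(n)\ne0$, subtracting $\nu(n)$ from $t$ involves no borrowing, so $t\ge\nu(n)$ and $\gamma(t-\nu(n))=\gamma(t)-n$. For such $t$,
$$(\varphi(w_L)\xi)_t=y(\gamma(t)),\qquad\text{where }y=\sum_s(c_0(s)+c_1(s)w)V_sx.$$
Apply (M) and let $L\to\infty$ through the admissible values. We obtain
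$$\prod_i(1-2m_i/B)\ \mathbb E\|y(g)\|^p\le\|c\|^p.$$
Letting $B\to\infty$ and pairing $y$ with $x^\sharp$ gives
$$\Big|\sum_s\big(c_0(s)[x,x]_s+c_1(s)[x,wx]_s\big)\Big|\le\|c\|. \tag{3.2}$$

*Step 3: separation.* Let $\mathcal K$ be the set of all vectors $(\eta(V_s\zeta),\eta(SV_s\zeta))_{s\in G}$, where $\zeta$ is in the unit ball of some $L^p(\mathbb Z\times G;L^p(N))$ and $\eta$ is in the dual unit ball. Taking $\ell^p$-sums shows that $\mathcal K$ is absolutely convex. Its support function is $\|c\|$. By (3.2), the vector $([x,x]_s,[x,wx]_s)_s$ lies in the closure of $\mathcal K$.

Choose approximating pairs $(\zeta_n,\eta_n)$. After taking a direct sum, they involve a single $N$. An ultrapower of $\ell^p(\mathbb Z;L^p(N))$ is a space $L^p(N')$, on which $S$ induces an isometry $U$. The sequences define $\tilde X$ in the unit ball of $L^p(G;L^p(N'))$ and a functional $\eta$ of norm at most one, with
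$$\eta(V_s\tilde X)=[x,x]_s,\qquad\eta(V_sU\tilde X)=[x,wx]_s.$$
In particular $\eta(\tilde X)=1$, so smoothness gives $\eta=[\tilde X,\cdot]_0$. Thus (3.1) holds with $X=U\tilde X$. ∎

## 4. From correlations to projections

The next lemma reduces a statement about two operators to a scalar one by means of the relative modular operator. This device is familiar in quantum information theory; compare [NS].

**Lemma 2.** *For every $t_0>1$ close enough to $1$, there are $\kappa>0$ and $\omega,\lambda\in\mathbb C$, with $|\omega|=1$ and $|\lambda|=t_0$, such that*
$$\operatorname{Re}\omega([a,b]+[b,a])\le\kappa(\|a\|^p+\|b\|^p) \tag{4.1}$$
*for all $N$ and $a,b\in L^p(N)$. Equality holds if and only if*
$$b=a(\lambda e+\lambda^{-1}(q-e))$$
*for a projection $e\in N_a$, where $q$ is the support of $|a|$.*

*Proof. The scalar inequality.* Let $\beta=|1-2/p|\in(0,1)$, and define $\Phi$ on $[1,\infty)$ by $\Phi(\cosh y)=\cosh\beta y$. Then $\Phi'(\cosh y)=\beta\sinh(\beta y)/\sinh y$. This decreases strictly for $y>0$, because $y\coth y$ increases. So $\Phi$ is strictly concave.

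Let $v_0=\cosh(p\log t_0)$. As $t_0\downarrow1$, the number $\Phi'(v_0)(v_0+1)-\Phi(v_0)$ tends to $2\beta^2-1\in(-1,1)$. For $t_0$ near $1$ we can therefore choose a unimodular $\omega$ with $\operatorname{Re}\omega^2$ equal to this number. Put $\kappa=\Phi'(v_0)^{1/2}$. The tangent line inequality at $v_0$ reads
$$\Phi(v)+\operatorname{Re}\omega^2\le\kappa^2(v+1).$$

Put $\chi(t)=\omega t+\bar\omega t^{p-1}$. Taking $v=\cosh(p\log t)$ and multiplying by $2t^p$, we get
$$|\chi(t)|\le\kappa(1+t^p)\qquad(t>0), \tag{4.2}$$
with equality exactly at $t=t_0^{\pm1}$. Let $\mu=\overline{\chi(t_0)}/|\chi(t_0)|$ and $\lambda=\mu t_0$. Since $\chi(1/t)=t^{-p}\overline{\chi(t)}$, the scalar pairs $(1,\lambda^{\pm1})$ give equality in (4.1). By (2.1), this proves the "if" part.

*The operator inequality.* We may assume $a,b\ne0$. Write $a=u|a|$, $b=v|b|$, $q=u^*u$ and $r=v^*v$. On $rL^2(N)q$ let $\Delta$ be the positive nonsingular operator with $\Delta^{iy}\zeta=|b|^{iy}\zeta|a|^{-iy}$. Thus $\Delta^p$ is the relative modular operator of $|b|^p$ and $|a|^p$. We use the standard formula [Hi]
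$$\Delta^s(m|a|^{p/2})=|b|^sm|a|^{p/2-s}\qquad(m\in rNq,\ 0\le s\le p/2).$$

Let $\xi=r|a|^{p/2}$ and $\eta=v^*u|a|^{p/2}$. With inner products linear in the second variable,
$$\langle\Delta^{s/2}\eta,\Delta^{s/2}\xi\rangle=\operatorname{tr}(|a|^{p-s}u^*v|b|^s)\qquad(0<s<p).$$
This equals $[a,b]$ for $s=1$, and $\overline{[b,a]}$ for $s=p-1$.

Put $\Lambda=(1+\Delta^p)^{1/2}$ and $K=\kappa^{-1}\chi(\Delta)(1+\Delta^p)^{-1}$. By (4.2), $K$ is a contraction. The left side of (4.1) equals $\kappa\operatorname{Re}\langle\Lambda\eta,K\Lambda\xi\rangle$. Moreover
$$\|\Lambda\xi\|^2=\|r|a|^{p/2}\|_2^2+\||b|^{p/2}q\|_2^2\le\|a\|^p+\|b\|^p, \tag{4.3}$$
and the same bound holds for $\|\Lambda\eta\|^2$. This proves (4.1).

*The equality case.* Equality in (4.1) forces equality in (4.3), so $q=r$. It also forces $\eta=K\xi$ and $\|K\Lambda\xi\|=\|\Lambda\xi\|$. Hence $\xi=\xi_++\xi_-$ with $\Delta\xi_\pm=t_0^{\pm1}\xi_\pm$.

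The unitaries $c_y=|b|^{iy}|a|^{-iy}$ of $qNq$ therefore satisfy
$$c_y|a|^{p/2}=t_0^{iy}\xi_++t_0^{-iy}\xi_-.$$
Using two values of $y$, we find $e\in qNq$ with $\xi_+=e|a|^{p/2}$. Since $m\mapsto m|a|^{p/2}$ is injective on $qNq$,
$$c_y=t_0^{iy}e+t_0^{-iy}(q-e)\qquad(y\in\mathbb R).$$
Comparing coefficients in $c_y^*c_y=q$ gives $e^*(q-e)=0$. So $e$ is a projection, and $(c_y)$ is a group. The identity $c_{y+y'}=c_y|a|^{iy}c_{y'}|a|^{-iy}$ then shows that $e\in N_a$. It follows that $|b|=|a|(t_0e+t_0^{-1}(q-e))$.

Finally, $\eta=K\xi$ gives $u^*v=\mu e+\bar\mu(q-e)=:m_0$. This is a unitary of $qNq$, so $(v-um_0)^*(v-um_0)=0$. Thus $v=um_0$, and $b$ has the stated form. ∎

For functions on a finite abelian group $\Gamma$ with values in a tracial algebra, put
$$(F'\star F)(s)=\sum_g\tau(F'(g)F(g-s)).$$
Recall that projections $P,P'$ satisfy $\tau(PP')\ge0$, with equality only if $PP'=0$.

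**Proposition 3.** *Let $w$ be a unital trace-preserving positive map on $M_k$ with property* (C). *Let $f:\Gamma\to M_k$ be projection-valued, with $\mathbb Ef=\delta1$ and $0<\delta<\delta_0(p)$. Then there are a von Neumann algebra $R$ with a faithful normal tracial state, and projection-valued $F,\tilde F:\Gamma\to R$, such that*
$$F\star F=\tilde F\star\tilde F=f\star f,\qquad\tilde F\star F=f\star wf. \tag{4.4}$$

*Proof.* On $G=\Gamma\times\mathbb Z_2$ put $e(g,0)=1-f(g)$ and $e(g,1)=0$. Then $\mathbb Ee=\theta1$, where $\theta=(1-\delta)/2$. Define $t_0>1$ by $t_0^p=(1-\theta)/\theta$. For small $\delta$, Lemma 2 applies to this $t_0$. Set
$$x=\lambda e+\lambda^{-1}(1-e),\qquad\rho=\theta(\lambda+\lambda^\sharp).$$
Since $\lambda^\sharp=t_0^p/\lambda$, direct calculation gives
$$\mathbb Ex=\mathbb Ex^\sharp=\rho1,\qquad\mathbb E\|x\|^p=1,\qquad\operatorname{Re}(\omega\rho)=\kappa. \tag{4.5}$$
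The last identity is the equality in (4.1) for the pair $(1,\lambda)$. In particular $\rho\ne0$.

Take $X,\tilde X$ as in (3.1), and let $h=\rho^{-1}\mathbb EX$. Taking $s=0$ in (3.1) gives $\mathbb E\|X\|^p=1$. Averaging (3.1) over $s$ gives $\mathbb E_g[X(g),h]=\rho$. Also $\mathbb E_g[h,X(g)]=\rho\|h\|^p$. Consequently
$$\mathbb E_g\operatorname{Re}\omega\big([h,X(g)]+[X(g),h]\big)=\kappa\big(\|h\|^p+\mathbb E\|X\|^p\big).$$
Every pair $(h,X(g))$ must therefore give equality in (4.1). So
$$X(g)=h\big(\lambda E(g)+\lambda^{-1}(q-E(g))\big)$$
for projections $E(g)\in N_h$, where $q$ is the support of $|h|$. Averaging over $g$ gives $\mathbb EE=\theta q$. The calculation behind (4.5) now gives $\|h\|=1$ and $\mathbb EX^\sharp=\rho h^\sharp$.

The same argument applied to $\tilde X$ produces $\tilde h$ and $\tilde E$. Averaging the last identity of (3.1) over $s$, and using $w(1)=1$, we get $\rho^2[\tilde h,h]=\rho^2$. Hence $\tilde h=h$ by strict convexity.

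Take $R=N_h$ with the trace $\tau_h$, and expand (3.1) using (2.1). The constant and linear terms on the two sides agree, since all means equal $\theta$ times the unit. The bilinear terms have the nonzero coefficient $(\lambda^\sharp-(\lambda^{-1})^\sharp)(\lambda-\lambda^{-1})$. Thus
$$E\star E=\tilde E\star\tilde E=e\star e,\qquad\tilde E\star E=e\star we.$$

Since $e\star e$ vanishes at $(0,1)$, we have $E(g,0)E(g,1)=0$ for $g\in\Gamma$. So $F(g)=q-E(g,0)-E(g,1)$ is a projection. Define $\tilde F$ likewise. The same formula recovers $f$ from $e$, and expanding gives (4.4). ∎

## 5. From projections to Jordan homomorphisms

**Lemma 4.** *Let $(F_x)_{x\in\Omega}$ be a finite family of projections. Let $\Omega$ be covered by three-element subsets, called blocks. Assume:*

- *(a) If distinct blocks $B,B'$ contain $x$, then $F_yF_{y'}=0$ for all $y\in B\setminus\{x\}$ and $y'\in B'\setminus\{x\}$.*
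- *(b) For distinct $x,y$ in a block $B$, one can choose $y_{B'}\in B'\setminus\{x\}$ for each block $B'\ni x$, with $y_B=y$, so that $F_x\le\sum_{B'\ni x}F_{y_{B'}}$.*

*Then $F_B:=F_yF_x$ is a projection independent of the distinct points $x,y\in B$, and $F_x=\sum_{B\ni x}F_B$.*

*Proof.* Let $B=\{x,y,z\}$. By (a), the sum in (b) is a projection, so $F_x=\sum_{B'}F_{y_{B'}}F_x$. Multiplying on the left by $F_y\vee F_z$ and using (a) gives $(F_y\vee F_z)F_x=F_yF_x$. Hence $F_yF_x=F_zF_x=:A_x$.

Taking adjoints gives $A_x^*=A_y=A_z$. By symmetry all three operators are equal and self-adjoint. A self-adjoint product of two projections is a projection. The last assertion is the first identity of the proof. ∎

**Proposition 5.** *A unital trace-preserving positive map $w$ on $M_k$ with property* (C) *is Jordan factorizable.*

*Proof. Step 1: the test function.* Choose projections $P_1,\dots,P_J\in M_k$ such that the vectors $(P_j,P_j\otimes P_j)$ span the same space as the vectors $(P,P\otimes P)$ for all projections $P$. Enlarge the list so that it is closed under $P\mapsto1-P$. The $P_j$ span $M_k$.

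A linear map $\pi$ that sends each $P_j$ to a projection is a Jordan $*$-homomorphism. Indeed it preserves adjoints, and $\pi(P)^2-\pi(P)$ depends linearly on $(P,P\otimes P)$.

Let $T_j=\{j\}\times\{1,2,3\}$ and $A=\bigcup_jT_j$. Write $P_a=P_j$ for $a\in T_j$. Let $H=\mathbb Z_3^A$, with coordinate axes $H_a$. Let $Y=\mathbb Z_m^A$, with $m\geq5$ and standard basis $(n_a)$, and put $s_{ab}=n_a-n_b$. On $\Gamma=Y\times H$ define
$$f=\sum_{a\in A}P_a\,1_{\{n_a\}\times H_a}.$$
Its mean is a positive scalar that tends to zero as $m\to\infty$. Fix $m$ large, and take $F,\tilde F$ from Proposition 3. We have
$$f\star wf=\sum_a3\tau(P_a\,wP_a)\,1_{\{0\}\times H_a}+\sum_{a\ne b}\tau(P_a\,wP_b)\,1_{\{s_{ab}\}\times(H_a+H_b)}, \tag{5.1}$$
and $f\star f$ is given by the same formula with $w=\mathrm{id}$.

Let $\mathcal D$ be the union of the sets appearing in (5.1). If $g-g'\notin\mathcal D$, then by (4.4)
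$$F(g)F(g')=\tilde F(g)\tilde F(g')=\tilde F(g)F(g')=0. \tag{5.2}$$

*Step 2: recovering the index $a$.* Call a coset of $\{0\}\times H_a$ a *line of direction $a$*. We apply Lemma 4 to $F$, with the lines as blocks. Condition (a) follows from (5.2). For (b), choose any nonzero $h_a\in H_a$ for each $a$. Then $\sum_aF(g-h_a)$ is a projection, and
$$\sum_g\tau\Big(F(g)\sum_aF(g-h_a)\Big)=3\sum_a\tau(P_a)=\sum_g\tau(F(g)).$$
Therefore $F(g)\le\sum_aF(g-h_a)$ for every $g$.

We obtain projections $F_\ell$ with $F(g)=\sum_{\ell\ni g}F_\ell$. If $F_\ell F_{\ell'}\neq0$, then $\ell-\ell'\subset\mathcal D$ by (5.2). In particular, distinct parallel lines in one fibre $\{y\}\times H$ give orthogonal projections. So the sum $Z_a(y)$ of the $F_\ell$ over all lines of direction $a$ in that fibre is a projection. Define $\tilde Z_a(y)$ in the same way from $\tilde F$. These projections have three properties.

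**(Z1)** $\sum_y\tau(Z_a(y))=\frac13(F\star F)(0,h_a)=\tau(P_a)$, and likewise for $\tilde Z_a$.

**(Z2)** Suppose $\tilde Z_a(y)Z_b(y')\ne0$. If $a\ne b$, then $y-y'=\pm s_{ab}$. If $a=b$, then $y-y'=\pm s_{ac}$ for some $c$, possibly $c=a$.

Indeed, the fibre of $\mathcal D$ over $y-y'$ must contain a coset of $H_a+H_b$.

**(Z3)** For $a\neq b$,
$$\sum_{c,d\in\{a,b\}}(\tilde Z_c\star Z_d)(s_{ab})=\tau(P_a\,wP_b).$$

To see this, sum (4.4) over the fibre above $s_{ab}$, use $\sum_hF(y,h)=3\sum_cZ_c(y)$, and discard the terms that vanish by (Z2).

Properties (Z2) and (Z3) also hold with no tildes or with two tildes, with $w$ replaced by the identity.

*Step 3: aligning the three copies of $P_j$.* Fix $j$. For distinct $a,b\in T_j$ put
$$\alpha_{ab}=(Z_a\star Z_b)(s_{ab})+(Z_a\star Z_b)(-s_{ab}),\qquad\beta_{ab}=(Z_a\star Z_a)(\pm s_{ab})\geq 0.$$
The sign in $\beta_{ab}$ is immaterial. Let $c$ be the third element of $T_j$. The six projections
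$$Z_b(y\pm s_{ab}),\qquad Z_a(y\pm s_{ab}),\qquad Z_a(y\pm s_{ac})$$
are mutually orthogonal by (Z2). Indeed, all differences of their positions have $a$-coordinate $0$ or $\pm2$, and the first two positions differ by $2s_{ab}$. Pairing them with $Z_a(y)$ and summing over $y$ gives
$$\alpha_{ab}+2\beta_{ab}+2\beta_{ac}\le\tau(P_j).$$
On the other hand, (Z3) gives
$$\alpha_{ab}+\beta_{ab}+\beta_{ba}=\tau(P_j).$$
Summing both over the six ordered pairs yields $4\sum\beta_{ab}\le2\sum\beta_{ab}$. So every $\beta_{ab}$ vanishes, and $\alpha_{ab}=\tau(P_j)$. By (Z1),
$$Z_a(y)\le Z_b(y+s_{ab})+Z_b(y-s_{ab}). \tag{5.3}$$

Now apply Lemma 4 to the projections $Z_a(y)$, $(a,y)\in T_j\times Y$, with the blocks
$$\{(a,y+\epsilon n_a):a\in T_j\},\qquad y\in Y,\ \epsilon=\pm.$$
Each point lies in exactly two blocks. Condition (b) is (5.3). Condition (a) says that $Z_b(y-s_{ab})Z_c(y+s_{ac})=0$ for $b,c\in T_j\setminus\{a\}$. This follows from (Z2), since the two positions differ by $2$ in the $a$-coordinate. We obtain projections $W_j^\epsilon(y)$ with
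$$Z_a(y)=W_j^+(y-n_a)+W_j^-(y+n_a)\qquad(a\in T_j). \tag{5.4}$$
In the same way we obtain $\tilde W_j^\epsilon(y)$.

*Step 4: the Jordan homomorphisms.* Suppose $\tilde W_j^\epsilon(y)W_l^{\epsilon'}(y')\ne0$. By (Z2),
$$y-y'+\epsilon n_a-\epsilon'n_b=\pm s_{ab}\qquad\text{for all }a\in T_j,\ b\in T_l,\ a\ne b.$$
So $y-y'$ is supported in $\{a,b\}$ for each such pair. No index belongs to all these pairs. Hence $y=y'$, and then $\epsilon=\epsilon'$. The same holds with no tildes or with two.

Regard $W_j^\epsilon$ and $\tilde W_j^\epsilon$ as projections in $R'=\ell^\infty(Y;R)$, with the finite trace $\tau'=\sum_y\tau$. Inserting (5.4) in (Z3) now gives, for all $j,l$,
$$\tau'(\tilde W_j^+W_l^+)+\tau'(W_j^-\tilde W_l^-)=\tau(P_j\,wP_l), \tag{5.5}$$
$$\sum_\epsilon\tau'(W_j^\epsilon W_l^\epsilon)=\sum_\epsilon\tau'(\tilde W_j^\epsilon\tilde W_l^\epsilon)=\tau(P_jP_l). \tag{5.6}$$

By (5.6), the assignment $P_j\mapsto W_j^+\oplus W_j^-$ extends to a linear $L^2$-isometry $\pi^+\oplus\pi^-:M_k\to R'\oplus R'$. By Step 1, $\pi^+$ and $\pi^-$ are Jordan $*$-homomorphisms. Define $\tilde\pi^\pm$ likewise, and set
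$$\pi=\pi^+\oplus\tilde\pi^-,\qquad\tilde\pi=\tilde\pi^+\oplus\pi^-.$$
With $\tau''=\tau'\oplus\tau'$, identity (5.5) says that $\tau''(\tilde\pi(x)\pi(y))=\tau(x\,w(y))$.

Finally, $\tau''(\pi(1))+\tau''(\tilde\pi(1))=2$ and $\tau''(\tilde\pi(1)\pi(1))=1$. Hence $\pi(1)=\tilde\pi(1)$, and this projection has trace one. Cutting down by it finishes the proof. ∎

## 6. Proofs of Theorems B and A

*Proof of Theorem B.* The map $w$ is a contraction on $S^p_k$, by the Russo–Dye theorem and interpolation. The implications (4)⇒(3)⇒(2) are immediate, and (4)⇒(1) is transference. By Propositions 1 and 5, each of (1) and (2) implies (5).

Assume (5). Setting $x=1$ or $y=1$ shows that $\pi$ and $\tilde\pi$ preserve the trace. Give $\mathcal A=M_k\oplus M_k$ and $R\oplus R^{\rm op}$ the averaged traces. Let $\iota(x)=x\oplus x^{\mathsf T}$, and define
$$j(a\oplus b)=\big(\pi_+(a)+\pi_-(b^{\mathsf T})\big)\oplus\big(\pi_+(b^{\mathsf T})+\pi_-(a)\big).$$
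This is a unital trace-preserving $*$-homomorphism $\mathcal A\to R\oplus R^{\rm op}$, and $j\iota(x)=\pi(x)\oplus\pi(x)$. Define $\tilde j$ from $\tilde\pi$ in the same way. Then
$$\tau\big(\tilde j(a\oplus b)\,j\iota(x)\big)=\tfrac12\tau\big((a+b^{\mathsf T})w(x)\big)=\tau\big((a\oplus b)\,\iota w(x)\big).$$
So $W=\tilde j^*j$ satisfies $W\iota=\iota w$.

The map $W$ is factorizable in the sense of [HM]. So is its delay $W_L$, being a cyclic permutation followed by $W\oplus\mathrm{id}\oplus\dots\oplus\mathrm{id}$. We use [HM, Theorem 4.4], in the tracial form stated in [Du, Section 2]. It says that the powers of a factorizable map have the form $J^*\alpha^nJ$, where $J$ is a unital trace-preserving $*$-homomorphism into a finite von Neumann algebra and $\alpha$ is a trace-preserving automorphism. Applying $\iota$ coordinatewise, we get
$$w_L^n=\iota^*J^*\alpha^nJ\iota\qquad(n\ge0).$$
Since $J\iota$ is isometric on both $L^p$ and $L^{p'}$, this proves (4). ∎

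*Proof of Theorem A.* The map $w$ is unital and trace-preserving. It is completely positive, with Kraus operators $(E_{ij}-E_{ji})/\sqrt2$, $i<j$. Haagerup and Musat [HM] showed that it is not factorizable. We need the stronger fact that it is not Jordan factorizable.

Suppose it is, and put $\pi'(x)=\tilde\pi(x^{\mathsf T})$. For each rank-one projection $P$ we have $\tau(P^{\mathsf T}w(P))=0$, so $\pi'(P)\pi(P)=0$. Hence $\pi'_{\epsilon'}(P)\pi_\epsilon(P)=0$ for all signs $\epsilon,\epsilon'$.

To $\pi_+$ attach the elements $v_i=\pi_+(E_{i1})$, and to $\pi_-$ attach $v_i=\pi_-(E_{1i})$. In both cases
$$v_i^*v_j=\delta_{ij}\pi_\pm(E_{11}),\qquad\sum_iv_iv_i^*=\pi_\pm(1).$$
Write $v(\xi)=\sum_i\xi_iv_i$. Then $\pi_+(\xi\xi^*)=v(\xi)v(\xi)^*$ in the first case, and $\pi_-(\xi\xi^*)=v(\bar\xi)v(\bar\xi)^*$ in the second. Attach elements $v_i'$ to $\pi'_\pm$ in the same way.

For equal signs we get $\sum\bar\xi_i\xi_jv_i'^*v_j=0$ for all $\xi\in\mathbb C^3$, so every $v_i'^*v_j$ vanishes. With $z=\pi_+(1)$ and $z'=\pi'_+(1)$, this gives $z'z=(1-z')(1-z)=0$. Thus $z'=1-z$.

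Now take $v_i$ from $\pi_+$ and $v_i'$ from $\pi'_-$. Both maps send $1$ to $z$. Put $a_{ij}=v_i'^*v_j$, $e=\pi_+(E_{11})$ and $e'=\pi'_-(E_{11})$. This time $\sum\xi_i\xi_ja_{ij}=0$ for all $\xi$, so $a_{ij}=-a_{ji}$. Also
$$\sum_ia_{ij}^*a_{il}=v_j^*zv_l=\delta_{jl}e.$$
The equations with $j\ne l$ say that $a_{12},a_{23},a_{31}$ have orthogonal ranges. Those with $j=l$ give $a^*a=e/2$ for each of these three elements. Their ranges lie under $e'$, so
$$3\tau_R(e)\le\tau_R(e')=\tau_R(z)/3=\tau_R(e).$$
Hence $z=0$. Exchanging $\pi$ and $\pi'$ gives $z'=0$, contradicting $z'=1-z$.

By Theorem B, $w_L$ violates (M) for all large $L$. So does $u_L$, whose restriction to the block-diagonal matrices is $w_L$.

Theorem B also shows that $w$ has no rigid factorisation. But $w$ is obtained from $u_L$ by embedding $M_3$ as the last diagonal block and compressing to the first. These two maps are an isometry and the adjoint of an isometry. So $u_L$ has no rigid factorisation either. ∎

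## 7. Proofs of Theorems C and D

*Proof of Theorem C.* Complete positivity is clear. Consider the analytic family
$$u_z(x)=h^{pz/2}(P_+xP_++P_-xP_-)h^{pz/2}.$$
It is contractive on $M_2$ when $\operatorname{Re}z=0$. It is contractive on $S^1_2$ when $\operatorname{Re}z=1$, since then $\|u_z(P_\pm)\|_1=\tau(h^pP_\pm)=\tau(P_\pm)$. By Stein interpolation, $u=u_{1/p}$ is a contraction on $S^p_2$.

Suppose $u=T'^*T$. For a projection $P\in M_2$, the pair $(1,\lambda P+\lambda^{-1}(1-P))$ gives equality in (4.1). So does its image under $T$. Hence $T(P)=T(1)e_P$ for a projection $e_P\in N_{T(1)}$.

The same argument with exponent $p'$ gives $T'(y)=T'(1)\pi(y)$, where $\pi:M_2\to N_{T'(1)}$ is linear and unital and sends projections to projections. So $\pi$ is a Jordan $*$-homomorphism. Write the polar decomposition $T'(1)=vd$.

Since $u(1)=h$, the unit vectors $T(1)$ and $T'(h^{p-1})=vd\,\pi(h)^{p-1}$ have pairing $1$. Therefore
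$$T(1)=bv^*,\qquad\text{where }b=d^{p'-1}\pi(h).$$
It follows that $T(P_+)=be'v^*$, where $e'=v^*e_{P_+}v$ commutes with $b$. Thus
$$\tfrac12\sqrt{h_1h_2}=\tau(\sigma u(P_+))=\operatorname{tr}(d\,\pi(\sigma)\,be'). \tag{7.1}$$

Choose $y\in\mathbb R$ with $(h_1/h_2)^{iy}=-1$. Then $\pi(h)^{iy}$ is a scalar multiple of $\pi(E_{11}-E_{22})$, so it anticommutes with $\pi(\sigma)$. Conjugation by $b^{iy}$ is a modular automorphism of the corner supporting $b$, and so preserves $\operatorname{tr}$ there. It fixes $d$, $b$ and $e'$, and it sends $\pi(\sigma)$ to $-\pi(\sigma)$. Hence the right side of (7.1) is zero, a contradiction. ∎

*Proof of Theorem D.* By Clarkson's inequalities, $D$ is a contraction on $\ell^p_2(L^p(N))$ for every $N$. Consider
$$C=2^{-1/r}\big(1+\tfrac i2(S+S^{-1})\big)\quad\text{on }\ell^p(\mathbb Z;L^p(N)).$$
It is the average of two block-diagonal operators with blocks $D$, so it is a contraction. Its symbol has modulus at most $\varrho=2^{1/2-1/r}<1$. The kernel of $C^n$ has at most $2n+1$ nonzero terms, so Parseval and Cauchy–Schwarz give $\|C^n\|\le\sqrt{2n+1}\,\varrho^n$.

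Let $A=S^{-L}C$. By the Neumann series, $\|(1-A)^{-1}\|\le K_p$, with $K_p$ independent of $L$ and $N$. So every unit vector $\zeta$ satisfies $\|A\zeta\|\le1$ and $\|\zeta-A\zeta\|\ge1/K_p$. Uniform convexity gives $\|1+A\|\le2-\varepsilon_p$. Since $\varphi_L(S)=S^{L+2}(1+A)$, the upper bound follows.

For the lower bound, take $x=(1,0)$ if $p<2$, and $x=(1,-i)$ if $p>2$. Then $\|Dx\|_p=\|x\|_p$. Let $V$ exchange the two coordinates, so that $D=2^{-1/r}(1+iV)$, and put $\xi_t=V^tx$. For $3\le t<L$,
$$(\varphi_L(D_L)\xi)_t=2V^tDx.$$
Hence $\|\varphi_L(D_L)\|\ge2(1-3/L)^{1/p}$. ∎
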